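# Inadmissibility of likelihood ratio and $C(\alpha)$-type tests in regular parametric models

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that the likelihood ratio (LR) test is inadmissible in regular models as a rule. Consider a simple hypothesis in an analytic model with a compact $d$-dimensional parameter space. Unless the model lies in an exponential family of dimension $d+1$, at every sufficiently large sample size another test has exactly the same size and strictly greater power against every alternative. The number $d+1$ is sharp for each $d$. For a Cauchy or Student location parameter on the real line, six observations suffice. A version with an arbitrarily thin indifference zone allows nuisance parameters.

For two or more restrictions and general nuisance parameters, we also give an explicit improvement under a curvature condition. A single correction, applicable to the LR, Wald, score, $C(\alpha)$ and $\mathrm{LRC}_\alpha$ tests, preserves null rejection probabilities up to $o(n^{-1})$. It raises power by a term of order $n^{-1}$ against every local alternative.

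## 1. Introduction

Since Wald (1943), the main justification for the LR test has been its large-sample optimality. Dufour and Tuvaandorj (2025) cite the optimality of LR tests as a reason for building their $\mathrm{LRC}_\alpha$ statistic, which is robust to boundaries and misspecification. Behind this lies a basic question. When the model is correct and regular, can the LR test be beaten against all alternatives at once?

This paper shows that it usually can. There are three results.

1. **Simple hypotheses.** If the LR test is admissible at a fixed critical value for infinitely many sample sizes, then the model has codimension at most one in an exponential family (Theorem 4.2). The null value may lie on the boundary. Codimension one does occur (Proposition 4.4).

2. **Composite hypotheses.** Suppose the data can be displaced in enough ways that leave the shape of the null likelihood unchanged. Then some test has a strictly smaller error probability at every null point and at every alternative outside an arbitrarily thin zone (Theorem 4.3).

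3. **An explicit improvement.** With $q\ge2$ restrictions, the usual tests ignore the observed information in the directions orthogonal to the estimated departure from the null. Using it gives a uniform gain of order $n^{-1}$ (Theorem 4.1).

Positive admissibility results for exponential families are due to Birnbaum (1955), Stein (1956) and Kiefer and Schwartz (1965). Andrews and Ploberger (1995) and Andrews (1996) obtain asymptotic versions in nonstandard problems. Familiar examples in which the LR test is dominated exploit a special group structure (Lehmann, 2006) or a lack of similarity under inequality constraints (Perlman and Wu, 1999). Fry (2026) gives related examples for Wald and conditional LR tests under constraints. Farrell (1968) and Brown and Marden (1989) characterize limits of Bayes tests, and our Lemma A.1 is a version of their necessary condition. The new step is a general argument that the LR test violates it.

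In higher-order theory, Efron (1975), Pfanzagl and Wefelmeyer (1978) and Amari (1985) relate the power loss for a scalar restriction to statistical curvature. For several restrictions, Mukerjee (1990) compares tests by average power; see also Ghosh (1991). To our knowledge, neither a uniform improvement at this order nor a general finite-sample inadmissibility theorem was available. The idea that unconditional performance can be improved by trading errors across values of an ancillary statistic appears in Cox (1958) and Brown (1990).

Section 2 defines the corrected test and Section 3 explains the finite-sample argument. Section 4 states the results, Section 5 applies them, and Section 6 concludes. Proofs are in the Appendix.

**Notation.** $\nabla$ is the gradient in $\theta$, and $\phi_q$ is the standard normal density on $\mathbb R^q$. The unit sphere of $\mathbb R^q$ is $\mathbb S$, with surface measure $du$. We write $\varepsilon=n^{-1/2}$.

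## 2. A corrected likelihood ratio test

Let $X_1,\dots,X_n$ be i.i.d. with density $f(x,\theta)$, $\theta\in\Theta\subset\mathbb R^d$, and put $\ell=\log f$. Write $\theta=(\psi,w)$ with $\psi\in\mathbb R^q$. The null set is $\Theta_0=\{\theta\in\Theta:\psi=0\}$. Every smooth restriction of full rank has this form locally.

Let $\hat\theta$ and $\tilde\theta=(0,\tilde w)$ maximize the likelihood over $\Theta$ and $\Theta_0$. The LR test rejects when
$$\mathrm{LR}=2\sum_i\{\ell(X_i,\hat\theta)-\ell(X_i,\tilde\theta)\}>c.$$
Throughout, $c>0$ and $r=\sqrt c$.

Let $I(w)$ be the information matrix at $(0,w)$. Choose a smooth matrix $C(w)$ that maps the plane $\{\psi=0\}$ to itself and satisfies $C'IC=I_d$. Define
$$s(x,w)=C'\nabla\ell(x,(0,w)),\qquad h(x,w)=C'\nabla^2\ell(x,(0,w))\,C,$$
partitioned like $(\psi,w)$. Then $s_1$ is Neyman's standardized effective score. The estimated direction of departure is
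$$\hat u=\sum_i s_1(X_i,\tilde w)\Big/\Big\|\sum_i s_1(X_i,\tilde w)\Big\|.$$

The correction uses a scalar function $m(x,w,u)$, even in $u\in\mathbb S$, such that under $(0,w)$
$$E\,m=0,\qquad E[m\,s]=0,\qquad E[m\,h_{11}]=I_q-uu'. \tag{2.1}$$
Put $v(w,u)=E\,m^2$. For a constant $\kappa>0$, let
$$k(w,u)=\frac\kappa2E\big[m\{r^2(u's_1)^2-\|s\|^2-\operatorname{tr}h_{22}\}\big]+\frac{\kappa^2v}{2}\Big(r-\frac{q-1}{r}\Big). \tag{2.2}$$
Given a statistic $T$, such as LR, set $R=\sqrt{\max(T,0)}$. The corrected test rejects when
$$R^*=R+\frac1n\Big\{\kappa\sum_{i=1}^n m(X_i,\tilde w,\hat u)-k(\tilde w,\hat u)\Big\}>r. \tag{2.3}$$

**Comparison with the LR statistic.** LR records only the height of the likelihood. By (2.1), the correction favours rejection when the likelihood is unusually flat in the directions orthogonal to $\hat u$, so that more alternatives fit the data. When $q=1$ there are no such directions.

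**Comparison with $C(\alpha)$-type statistics.** At a null point, write $Y[g]=\varepsilon\sum_i\{g(X_i)-Eg\}$, $Z=Y[s_1]$ and $V=Y[s_2]$. The correction applies to every statistic with an expansion
$$T=\|Z\|^2+\varepsilon\{a_1Z'Y[h_{11}]Z+a_2Z'Y[s_1s_1']Z+N\}+\varepsilon^2T_2+O^*(\varepsilon^3). \tag{2.4}$$
Here $a_1,a_2$ are constants and $T_2$ is a polynomial in standardized sums. The term $N$ is a polynomial in $(Z,V)$ plus a linear combination of products $Z_iV_jY[g]$. Coefficients are bounded over the null points considered. The symbol $O^*(\varepsilon^j)$ denotes a term bounded by $\varepsilon^j$ times a power of $\log n$, outside an event of probability $o(n^{-1})$.

The usual statistics, computed at the maximum likelihood estimators, have this form. With $S=(Z',V')'$, Taylor expansion gives
$$\sqrt n\,C^{-1}(\hat\theta-\theta_0)=S+\varepsilon\{Y[h]S+\text{quadratic in }S\}+O^*(\varepsilon^2).$$
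To order $\varepsilon$, and up to terms linear in $S$, the expected, observed and outer-product information estimates are $I_d$, $I_d-\varepsilon Y[h]$ and $I_d+\varepsilon Y[ss']$. Substitution yields:

| Statistic | $(a_1,a_2)$ |
|---|---|
| LR; Wald or score with observed information | $(1,0)$ |
| Wald with expected information | $(2,0)$ |
| Score with expected information | $(0,0)$ |
| Sandwich Wald, $\mathrm C_\alpha$ and $\mathrm{LRC}_\alpha$ | $(0,-1)$ |

For the last entry, $\mathrm{LRC}_\alpha$ equals LR plus $\mathrm C_\alpha$ minus the score statistic with observed information.

## 3. Simple hypothesis

This section gives an informal account of the finite-sample argument. Fix $\theta_0\in\Theta_0$ and let
$$L(x,\theta)=\prod_i f(x_i,\theta)/f(x_i,\theta_0).$$
Displacing the observations in a direction $\xi$ changes $\log L$ at the rate $\Delta_\xi(\theta)=\partial_\xi\log L(x,\theta)$. These functions form the space
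$$\mathcal D=\operatorname{span}\big\{\theta\mapsto\partial_{y_j}[\ell(y,\theta)-\ell(y,\theta_0)]\big\},$$
where $y$ ranges over the sample space and $j$ over its coordinates. Let $\mathcal D_0$ consist of the members that vanish on $\Theta_0$. For a simple hypothesis, $\mathcal D_0=\mathcal D$.

Suppose the LR test of $\theta=\theta_0$ were Bayes for a prior $\nu$. Then $\int L\,d\nu$ would be constant on the surface $\mathrm{LR}=c$. Take a sample on this surface that contains two copies of one group of observations.

If $\dim\mathcal D\ge d+2$, a suitable group has a displacement with $\Delta\not\equiv0$, $\Delta(\hat\theta)=0$ and $\nabla\Delta(\hat\theta)=0$. Apply this displacement to each copy separately. Both first derivatives of LR vanish, and so does the mixed second derivative. The mixed derivative of the Bayes statistic is $\int\Delta^2L\,d\nu$, so $\Delta$ vanishes on the support of $\nu$.

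The Bayes statistic then ignores this displacement whatever the other observations are. The LR statistic does not, because the other observations move $\hat\theta$.

## 4. Inadmissibility

The first result concerns a compact set $W$ of nuisance values with $\{0\}\times W$ interior to $\Theta$.

**Assumption 1 (Curvature).** We have $q\ge2$, and a function $m$, even in $u$, satisfies (2.1) for $w$ near $W$. If $a_2\neq0$, then also $E[m(u's_1)^2]=0$.

This holds if $1$, the entries of $s$, the distinct entries of $h_{11}$ and, when $a_2\ne0$, those of $s_1s_1'$ are linearly independent. Let $A$ be the residual from projecting $\operatorname{vech}h_{11}$ on the other functions. One may then take
$$m=\operatorname{vech}(I_q-uu')'\operatorname{Var}(A)^{-1}A.$$

**Assumption 2 (Edgeworth regularity).**

(a) Uniformly for $\theta$ near $\{0\}\times W$, the information is nonsingular, $\ell$ and $m$ are smooth in $\theta$ and $(w,u)$, and each derivative has a local envelope with bounded moments of all orders. Expectations may be differentiated under the integral sign.

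(b) Uniformly over null points and $O(\varepsilon)$-local alternatives, $\hat\theta$ and $\tilde\theta$ leave any fixed neighbourhood of the true value with probability $o(n^{-1})$.

(c) There is a vector $g(x,w)$ that begins with $s$ and has, under $(0,w)$, mean zero, identity covariance and bounded moments. Together with $1$, it spans the functions summed in (2.4), the derivatives of $\ell$ of orders one to three, and all the functions $m$ and $\partial_wm$. For each $b>0$,
$$\sup_{w\in W}\ \sup_{\|t\|>b}|Ee^{it'g}|<1.$$

**Theorem 4.1 (A uniform gain of order $n^{-1}$).** *Let Assumptions 1 and 2 hold, let $T$ satisfy (2.4) uniformly over null points and local alternatives, and put $\theta_n=(0,w)+\varepsilon C(w)(\delta',0')'$. Uniformly over $w\in W$ and bounded $\delta\in\mathbb R^q$,*
$$P_{\theta_n}(R^*>r)-P_{\theta_n}(R>r)=\frac1{2n}\int_{\mathbb S}\Big\{\frac{\kappa(q-1)}r-\kappa^2v(w,u)\Big\}(\delta'u)\,r^{q-1}\phi_q(ru-\delta)\,du+o(n^{-1}).$$
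*The leading term vanishes at $\delta=0$. Let $\bar v=\max_{W\times\mathbb S}v$ and $\kappa=(q-1)/(2r\bar v)$. Then the leading term is at least*
$$\frac{(q-1)^2}{4c\bar v}\cdot\frac1n\,\frac{\partial}{\partial t}P\{\chi^2_q(t\|\delta\|^2)>c\}\Big|_{t=1},$$
*which is positive for every $\delta\neq0$.*

In the language of Hodges and Lehmann (1970), the correction is worth at least $(q-1)^2/(4c\bar v)$ observations against every local alternative.

The remaining results compare exact error probabilities. They use only the following assumption.

**Assumption 3 (Analytic model).**

(a) The sample space $\mathcal X\subset\mathbb R^p$ is open and connected. The set $\Theta$ is compact and lies in a connected open set $U$. The function $\ell$ is real analytic on $\mathcal X\times U$.

(b) At some $\theta_0\in\Theta_0$, the score has mean zero and nonsingular covariance $-E\nabla^2\ell$. No other $\theta\in\Theta$ gives the same distribution as $\theta_0$. On a neighbourhood of $\Theta$, the functions $\ell,\nabla\ell,\nabla^2\ell$ have a $P_{\theta_0}$-integrable envelope.

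(c) For some nonempty open cone $\mathcal K\subset\mathbb R^q$, the set $\Theta$ contains all points near $\theta_0$ with $\psi\in\mathcal K$.

Part (c) allows the tested parameter to lie on the boundary. Away from $\theta_0$, the shape of $\Theta$ is arbitrary. Fix $0<c_0<c_1<\infty$.

**Theorem 4.2 (Simple hypothesis).** *Let Assumption 3 hold with $q=d$. Suppose the model cannot be written as*
$$f(x,\theta)=f(x,\theta_0)\exp\Big\{\sum_{j=1}^{d+1}\eta_j(\theta)t_j(x)-b(\theta)\Big\}.$$
*Then there is an $n_0$ such that, for all $n\ge n_0$ and $c\in[c_0,c_1]$, some test has the same size as the LR test and strictly greater power at every $\theta\in\Theta\setminus\{\theta_0\}$.*

**Theorem 4.3 (Composite hypothesis).** *Let Assumption 3 hold. Suppose that $\dim\mathcal D_0\ge d+2$ and that $\mathcal D_0$ has no common zero in $\Theta\setminus\Theta_0$. Then there is an $n_0$ with the following property. For all $n\ge n_0$, all $c\in[c_0,c_1]$ and every compact $K\subset\Theta\setminus\Theta_0$, some test rejects with strictly smaller probability than the LR test at every point of $\Theta_0$, and with strictly greater probability at every point of $K$.*

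**Proposition 4.4 (Sharpness).** *Let $X_i\sim N(\mu,I_{d+1})$ with $\|\mu\|=1$. The LR test of $\mu=(1,0,\dots,0)'$ is admissible for every $n\ge1$ and $c>d$.*

**Remark 4.5.**

1. The model of Proposition 4.4 satisfies Assumption 3 with $\mu=(\cos\|\theta\|,\ \theta'\sin\|\theta\|/\|\theta\|)'$ and $\|\theta\|\le\pi$. It lies in no exponential family of dimension $d$. Hence $d+1$ cannot be replaced by $d$ in Theorem 4.2.

2. The proofs of Theorems 4.2 and 4.3 use the test only near one sample, at which both maximizers are interior. They therefore also cover $\mathrm{LRC}_\alpha$ when it is computed at the maximum likelihood estimators with the Hessian as information estimate.

3. The correction $R^*-R$ may be truncated at $\pm n^{-1/4}$ without affecting Theorem 4.1. The corrected $\mathrm{LRC}_\alpha$ test then keeps its first-order validity under misspecification and at the boundary.

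## 5. Applications to location and survival regression models

### 5.1 Student location

Let $f(x,\theta)\propto\{\nu+(x-\theta)^2\}^{-(\nu+1)/2}$ with $\nu>0$ known. The Cauchy model has $\nu=1$. Here neither compactness nor a large sample is needed.

**Corollary 5.1.** *Let $\Theta=\mathbb R$, $n\ge6$ and $c>0$. Some test of $\theta=0$ has the same size as the LR test and strictly greater power at every $\theta\neq0$.*

Now add an unknown scale, and test that the location is zero over a compact rectangle containing a null point in its interior. By symmetry, the functions $\partial_x\ell(y,\cdot)+\partial_x\ell(-y,\cdot)$, $y>0$, lie in $\mathcal D_0$. They have distinct complex poles, so they are linearly independent. They all vanish only if the density is symmetric about zero. Thus Theorem 4.3 applies.

### 5.2 Weibull regression

Consider the survival design of Dufour and Tuvaandorj (2025), with the regressor $z\sim U(0,1)$ treated as random. For the log duration $y$,
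$$\ell=\log\eta+\zeta-e^\zeta,\qquad \zeta=\eta y+\beta_0+\beta_1z.$$
The hypothesis is $(\beta_0,\beta_1)=(-5,1)$, and $\eta$ is a nuisance parameter.

At $y=0$, the derivative $\partial_z\ell=\beta_1(1-e^{\beta_0+\beta_1z})$ is free of $\eta$. As $z$ varies, these functions span an infinite-dimensional space, and they all take their null values only when $\beta=(-5,1)'$. Hence Theorem 4.3 applies on compact rectangles, with or without the constraint $\eta\ge1$.

Theorem 4.1 applies as well, to all the statistics in the table. Up to standardization and additive constants, the effective scores are $l_i(1-e^\zeta)$ and the entries of $h_{11}$ are $-l_il_je^\zeta$. Here $l_1=1-\gamma_1y$ and $l_2=z-\gamma_2y$, where $\gamma_1$ is a positive multiple of $\Gamma'(2)+4.5$. Thus $(l_1,l_2)$ are affine coordinates for $(y,z)$. Comparing the coefficients of $e^{2\zeta}$, $1$ and $e^\zeta$, in that order, gives the linear independence that implies Assumption 1. Cramér's condition follows from analyticity (Bhattacharya and Ghosh, 1978, Lemma 2.2).

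### 5.3 The size of the gain

The gain is small when $q$ is small, but it can grow linearly with $q$. Take the LR test of $\theta=0$ in $y=z'\theta+e$. Let $z=\sqrt\Omega\,G$, with $e\sim N(0,1)$, $G\sim N(0,I_q)$ and a positive bounded nondegenerate $\Omega$ independent. Suppose the law of $\Omega$ is known and $E\Omega=1$. The projection of
$$-\frac{\Omega-1}{\operatorname{Var}\Omega}+\frac{\Omega\{(u'G)^2-1\}}{2E\Omega^2}$$
on the entries of $zz'-I_q$ satisfies (2.1). Hence $\bar v\le1/\operatorname{Var}\Omega+1/2$. At a fixed level $c\sim q$, so the guaranteed gain is at least of order $q$ observations.

## 6. Conclusion

For simple hypotheses in analytic models with a compact parameter space, the LR test can be admissible in large samples only within one dimension of an exponential family. With several restrictions and enough curvature, it is already improvable at order $n^{-1}$, as are its Wald, score and $C(\alpha)$-type relatives.

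The finite-sample improvements are not explicit, and Theorem 4.3 requires an indifference zone and a condition on $\mathcal D_0$. Exact admissibility for a general composite hypothesis remains open. All comparisons concern unconditional error probabilities.

## References

Amari, S. (1985). *Differential-Geometrical Methods in Statistics*. Springer.

Andrews, D. W. K. (1996). Admissibility of the likelihood ratio test when the parameter space is restricted under the alternative. *Econometrica* 64, 705–718.

Andrews, D. W. K. and W. Ploberger (1995). Admissibility of the likelihood ratio test when a nuisance parameter is present only under the alternative. *Ann. Statist.* 23, 1609–1629.

Bhattacharya, R. N. and J. K. Ghosh (1978). On the validity of the formal Edgeworth expansion. *Ann. Statist.* 6, 434–451.

Bhattacharya, R. N. and R. R. Rao (1976). *Normal Approximation and Asymptotic Expansions*. Wiley.

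Birnbaum, A. (1955). Characterizations of complete classes of tests of some multiparametric hypotheses, with applications to likelihood ratio tests. *Ann. Math. Statist.* 26, 21–36.

Brown, L. D. (1990). An ancillarity paradox which appears in multiple linear regression. *Ann. Statist.* 18, 471–493.

Brown, L. D. and J. I. Marden (1989). Complete class results for hypothesis testing problems with simple null hypotheses. *Ann. Statist.* 17, 209–235.

Cox, D. R. (1958). Some problems connected with statistical inference. *Ann. Math. Statist.* 29, 357–372.

Dufour, J.-M. and P. Tuvaandorj (2025). Mixed LR-$C(\alpha)$-type tests for irregular hypotheses, general criterion functions and misspecified models. arXiv:2510.17070.

Efron, B. (1975). Defining the curvature of a statistical problem. *Ann. Statist.* 3, 1189–1242.

Farrell, R. H. (1968). Towards a theory of generalized Bayes tests. *Ann. Math. Statist.* 39, 1–22.

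Frisch, J. (1967). Points de platitude d'un morphisme d'espaces analytiques complexes. *Invent. Math.* 4, 118–138.

Fry, J. (2026). Uniformly valid inference under interactive and high-dimensional constraints. arXiv:2608.22002.

Ghosh, J. K. (1991). Higher order asymptotics for the likelihood ratio, Rao's and Wald's tests. *Statist. Probab. Lett.* 12, 505–509.

Hodges, J. L. and E. L. Lehmann (1970). Deficiency. *Ann. Math. Statist.* 41, 783–801.

Kiefer, J. and R. Schwartz (1965). Admissible Bayes character of $T^2$-, $R^2$-, and other fully invariant tests for classical multivariate normal problems. *Ann. Math. Statist.* 36, 747–770.

Lehmann, E. L. (2006). On likelihood ratio tests. arXiv:math/0610835.

Mukerjee, R. (1990). Comparison of tests in the multiparameter case II. A third-order optimality property of Rao's test. *J. Multivariate Anal.* 33, 31–48.

Perlman, M. D. and L. Wu (1999). The emperor's new tests. *Statist. Sci.* 14, 355–381.

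Pfanzagl, J. and W. Wefelmeyer (1978). An asymptotically complete class of tests. *Z. Wahrsch. Verw. Gebiete* 45, 49–72.

Stein, C. (1956). The admissibility of Hotelling's $T^2$-test. *Ann. Math. Statist.* 27, 616–623.

Wald, A. (1943). Tests of statistical hypotheses concerning several parameters when the number of observations is large. *Trans. Amer. Math. Soc.* 54, 426–482.

## Appendix A. Proofs

### Theorem 4.1

Fix the null point $(0,w)$ and let $Y=Y[g]$. All bounds below are uniform in $w$ and $\delta$. By truncation and Bernstein's inequality, every standardized sum that occurs is at most $\log n$ outside an event of probability $o(n^{-1})$. This holds under both $(0,w)$ and $\theta_n$.

Write $Z=\rho u$ with $u\in\mathbb S$. Since $R^*-R=O^*(\varepsilon)$, only $\rho\in[r/2,2r]$ matters. Let $\mathbb E$ denote integration of the coordinates of $Y$ other than $Z$ against the standard normal law.

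*Expansions.* On this range, (2.4) gives $R=\rho+\varepsilon R_1+\varepsilon^2R_2+O^*(\varepsilon^3)$, where $2\rho R_1$ is the expression in braces in (2.4). The likelihood ratio of $\theta_n$ to $(0,w)$ is
$$e^{\delta'Z-\|\delta\|^2/2}\{1+\varepsilon L_1+O^*(\varepsilon^2)\},\qquad L_1=\tfrac12\delta'Y[h_{11}]\delta+\text{a nonrandom term}.$$

Let $\partial_j$ denote derivatives along the nuisance columns of $C(w)$. Differentiating $Em=0$ and $E[m\nabla_w\ell]=0$ along the null gives
$$E\,\partial_jm=0,\qquad E\,\partial_j^2m=-E[(\partial_jm)s_{2j}]=E[m(h_{22,jj}+s_{2j}^2)]. \tag{A.1}$$
Likewise $E\,\partial_js_1=0$. Hence $\hat u=u+\varepsilon u_1+O^*(\varepsilon^2)$, where each term of $u_1$ is a function of $Z$ times some $V_j$ times a linear function of $Y$. Therefore
$$\varepsilon\sum_i m(X_i,\tilde w,\hat u)=B+\varepsilon B_1+O^*(\varepsilon^2),$$
with $B=Y[m(\cdot,w,u)]$ and
$$B_1=\sum_jY[\partial_jm]V_j+\tfrac12\sum_{j,l}E[\partial_j\partial_lm]V_jV_l+Y[\partial_um]'u_1.$$

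*Gaussian moments.* The functions $m$ and $\partial_um$ are orthogonal to $s$. Their standardized sums are thus linear in the coordinates of $Y$ other than $(Z,V)$. Their products with a function of $(Z,V)$, or with $V_j$ times a linear function of $Y$, have $\mathbb E$-mean zero.

By (2.1), $E[m\,u'h_{11}u]=0$. With Assumption 1, this gives $\mathbb E[BR_1]=0$ for every $Z$. Since $B$ does not depend on $\rho$, we obtain
$$\mathbb EB=\mathbb E[BR_1]=\mathbb E[B\,\partial_\rho R_1]=0,\qquad \mathbb EB^2=v,\qquad \mathbb E[BL_1]=\tfrac12\{\|\delta\|^2-(\delta'u)^2\}. \tag{A.2}$$
By (A.1),
$$\mathbb EB_1=-\tfrac12E[m(\operatorname{tr}h_{22}+\|s_2\|^2)]. \tag{A.3}$$
The first Edgeworth polynomial of $Y$ is $p_1=\frac16\sum E[g_ig_jg_l]\,\mathrm{He}_{ijl}$, where the $\mathrm{He}_{ijl}$ are the third-order Hermite polynomials. Gaussian integration by parts gives
$$\mathbb E[Bp_1]=\tfrac12E[m\{\rho^2(u's_1)^2-\|s_1\|^2\}]. \tag{A.4}$$

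*Edgeworth approximation.* We use Theorem 20.1 of Bhattacharya and Rao (1976), in the uniform form used by Bhattacharya and Ghosh (1978). Under Assumption 2(c), the expectation of a uniformly bounded Borel function of $Y$ equals its integral against $(1+\varepsilon p_1+\varepsilon^2p_2)\phi$, where $p_2$ is a polynomial, up to two errors. One is $o(\varepsilon^2)$, uniformly in the function. The other is a constant times the Gaussian mean of the function's oscillation over balls of exponentially small radius.

Our integrands are smooth apart from the truncation at $\log n$ and level surfaces that are Lipschitz graphs in $\rho$. The second error is therefore negligible. The same theorem shows that strips of width $O^*(\varepsilon^3)$ around these surfaces have probability $o(\varepsilon^2)$. So the remainders in $R$ and $R^*$ may be dropped.

*Integration over the strip.* Fix $u$ and the coordinates other than $Z$. Both truncated statistics increase in $\rho$. They cross $r$ at points $\rho_0$ and $\rho_*$ satisfying
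$$\rho_0-\rho_*=\varepsilon\kappa B+\varepsilon^2(\kappa B_1-k-\kappa B\,\partial_\rho R_1)+O^*(\varepsilon^3),$$
$$\tfrac12(\rho_0+\rho_*)=r-\varepsilon(R_1+\kappa B/2)+O^*(\varepsilon^2),$$
with the right-hand sides evaluated at $\rho=r$.

Integrate $\rho^{q-1}\phi_q(\rho u-\delta)\{1+\varepsilon(p_1+L_1)+O^*(\varepsilon^2)\}$ from $\rho_*$ to $\rho_0$. With $\omega(u)=r^{q-1}\phi_q(ru-\delta)$, the midpoint rule gives
$$\omega(u)\Big[\varepsilon\kappa B+\varepsilon^2\Big\{\kappa B_1-k+\kappa B(p_1+L_1-\partial_\rho R_1)-\kappa B\Big(R_1+\frac{\kappa B}2\Big)\Big(\frac{q-1}r-r+\delta'u\Big)\Big\}\Big]+O^*(\varepsilon^3).$$
Apply $\mathbb E$ and use (A.2)–(A.4). By (2.2), the terms in braces that are free of $\delta$ cancel. The difference in rejection probabilities is therefore
$$\frac1{2n}\int_{\mathbb S}\big[\kappa\{\|\delta\|^2-(\delta'u)^2\}-\kappa^2v\,\delta'u\big]\omega(u)\,du+o(n^{-1}).$$

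On the sphere, $u\mapsto\delta'u$ has squared gradient $\|\delta\|^2-(\delta'u)^2$ and Laplacian $-(q-1)\delta'u$. Integration by parts gives
$$\int_{\mathbb S}\{\|\delta\|^2-(\delta'u)^2\}e^{r\delta'u}du=\frac{q-1}r\int_{\mathbb S}(\delta'u)\,e^{r\delta'u}du.$$
This proves the expansion.

For the stated $\kappa$, the factor in braces in the theorem is even in $u$ and at least $(q-1)^2/(4c\bar v)$. Pairing $u$ with $-u$ replaces $(\delta'u)e^{r\delta'u}$ by $(\delta'u)\sinh(r\delta'u)\ge0$. Finally, the divergence theorem shows that $\frac12\int(\delta'u)\omega(u)\,du$ is the derivative of the noncentral chi-square probability in the statement. ∎

### Theorems 4.2 and 4.3

For smooth functions $g$ on $U$ we use two kinds of nonzero linear functional. In the composite case,
$$\Lambda g=\int_Kg\,d\nu_1-\int_{\Theta_0}g\,d\nu_0, \tag{A.5}$$
with finite measures $\nu_0,\nu_1\ge0$.

In the simple case, let $\Theta^\sharp$ be the closure of
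$$\{(\theta,(\theta-\theta_0)/\|\theta-\theta_0\|):\theta\in\Theta\setminus\{\theta_0\}\}.$$
The function
$$g^\sharp=\frac{g(\theta)-g(\theta_0)-\nabla g(\theta_0)'(\theta-\theta_0)}{\|\theta-\theta_0\|^2}$$
extends continuously to this compact set. We use
$$\Lambda g=a\,g(\theta_0)+b'\nabla g(\theta_0)+\int g^\sharp d\nu, \tag{A.6}$$
with a finite measure $\nu\ge0$ on $\Theta^\sharp$.

**Lemma A.1.** *Suppose the conclusion of Theorem 4.3 fails for given $n,c,K$, or that of Theorem 4.2 fails for given $n,c$. Then there is a functional (A.5), respectively (A.6), with coefficients and measures not all zero, such that $F(x)=\Lambda L(x,\cdot)$ satisfies $F\cdot(\mathrm{LR}-c)\ge0$ everywhere.*

*Proof.* Let $\varphi$ be the LR test. Consider compactly supported functions $\chi$ with $0\le\varphi+\chi\le1$. The change in rejection probability is $G_\chi(\theta)=E_{\theta_0}[\chi L(\cdot,\theta)]$, which is smooth on $U$. These functions form a convex set containing $0$.

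In the composite case, this set misses the open convex cone of continuous functions that are negative on $\Theta_0$ and positive on $K$. Separation in $C(\Theta_0\cup K)$ gives (A.5) with $\Lambda G_\chi\le0$ for all $\chi$.

In the simple case, let $\mathcal C\subset\mathbb R^{d+1}\times C(\Theta^\sharp)$ be the cone generated by the triples $(G_\chi(\theta_0),\nabla G_\chi(\theta_0),G_\chi^\sharp)$. By hypothesis it contains no $(0,0,g)$ with $g>0$. There are two possibilities.

- The projection of $\mathcal C$ on $\mathbb R^{d+1}$ is not onto. A supporting functional of the projection then gives (A.6) with $\nu=0$.
- The projection is onto. Each vector of $\mathbb R^{d+1}$ then has a preimage in $\mathcal C$ of comparable norm, built from preimages of the signed basis vectors. So the convex cone $\mathcal C-\{(0,0,g):g>0\}$ is open. Separating it from $0$ gives (A.6).

In all cases $E_{\theta_0}[\chi F]=\Lambda G_\chi\le0$ for every $\chi$. Hence $F\le0$ almost everywhere on $\{\varphi=0\}$ and $F\ge0$ almost everywhere on $\{\varphi=1\}$. Both $F$ and LR are continuous, which completes the proof. ∎

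Call a finite-dimensional space $\mathcal E\subset\mathcal D_0$ *separating* if it has no common zero in $\Theta\setminus\Theta_0$. In the simple case we also require that its gradients at $\theta_0$ span $\mathbb R^d$. Fix a finite list $y$ of sample points whose displacements produce every member of $\mathcal E$. Let $J(\theta)$ be the matrix with rows $(\Delta_j(\theta),\nabla\Delta_j(\theta)')$ for a basis $(\Delta_j)$ of $\mathcal E$.

Call a sample $x$ *critical* if:

- near $x$, the maximizers $\hat\theta$ and $\tilde\theta$ are unique and nondegenerate, and are interior to $\Theta$ and relatively interior to $\Theta_0$;
- $\mathrm{LR}(x)=c$ and $d\,\mathrm{LR}(x)\ne0$;
- $d\hat\theta(x)$ maps onto $\mathbb R^d$.

**Lemma A.2.** *Let $\mathcal E$ be separating, with $\dim\mathcal E\ge d+2$. Suppose a critical sample $x$ contains two disjoint copies of $y$, and $J$ has constant rank near $t=\hat\theta(x)$. Then no functional as in Lemma A.1 exists.*

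*Proof.* Suppose one does, and write $L=L(x,\cdot)$.

*Step 1.* We first establish two facts.

(i) If $\Delta\in\mathcal E$ and $\Lambda(\Delta^2L)=\Lambda(\Delta L)=0$, then $\Lambda(\Delta g)=0$ for every smooth $g$.

(ii) The equalities $\Lambda L=\Lambda(\Delta L)=\Lambda(\Delta^2L)=0$ cannot hold for all $\Delta\in\mathcal E$.

For (A.5), the equality $\Lambda(\Delta^2L)=0$ forces $\Delta=0$ on the support of $\nu_1$. This gives (i). If it holds for all $\Delta\in\mathcal E$, then $\nu_1=0$. Then $\Lambda L=0$ forces $\nu_0=0$, which proves (ii).

For (A.6), put $g^\flat=\{g(\theta)-g(\theta_0)\}/\|\theta-\theta_0\|$, which is continuous on $\Theta^\sharp$. Since $\Delta(\theta_0)=0$,
$$\Lambda(\Delta^2L)=\int(\Delta^\flat)^2L\,d\nu,\qquad \Lambda(\Delta g)=g(\theta_0)\Lambda\Delta+\int\Delta^\flat g^\flat d\nu.$$
The hypotheses of (i) give $\Delta^\flat=0$ on the support of $\nu$, and then $\Lambda\Delta=0$. This proves (i). The functions $\Delta^\flat$ have no common zero on $\Theta^\sharp$. So the equalities in (ii) would give $\nu=0$, then $b=0$, then $a=0$.

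*Step 2.* Put $D=(\mathrm{LR}-c)/2$. Since $dD(x)\ne0$ and $FD\ge0$, near $x$ we have $F=\lambda D$ with $\lambda$ smooth and nonnegative.

Let $H$ be minus the Hessian of the log likelihood at $t$. For $\Delta\in\mathcal E$, let $\xi$ and $\xi'$ be displacements of the first and second copies of $y$ that both produce $\Delta$. The envelope and implicit function theorems, together with $\Delta|_{\Theta_0}=0$, give
$$\partial_\xi D=\Delta(t),\qquad \partial_\xi\hat\theta=H^{-1}\nabla\Delta(t),\qquad \partial_{\xi'}\partial_\xi D=\nabla\Delta(t)'H^{-1}\nabla\Delta(t). \tag{A.7}$$
The two displacements involve different observations, so $\partial_{\xi'}\partial_\xi L=\Delta^2L$. Differentiating $F=\lambda D$ at $x$ therefore yields
$$\Lambda(\Delta L)=\lambda\Delta(t), \tag{A.8}$$
$$\Lambda(\Delta^2L)=\lambda\,\nabla\Delta(t)'H^{-1}\nabla\Delta(t)+(\partial_\xi\lambda+\partial_{\xi'}\lambda)\Delta(t). \tag{A.9}$$
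If $\lambda(x)=0$, then $d\lambda(x)=0$ because $\lambda\ge0$. As $\Lambda L=F(x)=0$, this contradicts (ii). Hence $\lambda(x)>0$.

Since $\dim\mathcal E\ge d+2$, there is a nonzero $\Delta_*\in\mathcal E$ with $\Delta_*(t)=0$ and $\nabla\Delta_*(t)=0$. By (A.8), (A.9) and (i), we have $\Lambda(\Delta_*g)=0$ for all $g$.

Let $\Gamma$ be the set of samples near $x$ that satisfy $D=0$ and leave the first copy of $y$ unchanged. Identity (A.8) needs only that copy, so it holds at every point of $\Gamma$. Consequently
$$\Delta_*=0\quad\text{on }\hat\theta(\Gamma).$$

*Step 3.* Restrict all differentials to displacements that fix the first copy. The second copy has the same first-order effects as the first. So $dD$ is still nonzero and $d\hat\theta$ is still onto.

If $d\hat\theta$ maps $\ker dD$ onto $\mathbb R^d$, then $\hat\theta(\Gamma)$ contains an open set.

Otherwise $\ker d\hat\theta\subset\ker dD$, so $dD=\beta'd\hat\theta$ for some $\beta\ne0$. In this case $\hat\theta(\Gamma)$ contains a hypersurface through $t$ with tangent space $\beta^\perp$. Put $e=H^{-1}\beta$. Applying (A.7) to the second copy gives $\Delta(t)=e'\nabla\Delta(t)$ for all $\Delta\in\mathcal E$. Thus $(1,-e')'\in\ker J(t)$.

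Because $J$ has constant rank, $e$ extends to a smooth vector field near $t$ with $e(\theta)'\nabla\Delta_*(\theta)=\Delta_*(\theta)$. Its flow preserves the zero set of $\Delta_*$. It is transversal to the hypersurface, since $\beta'H^{-1}\beta>0$.

In either case $\Delta_*$ vanishes on an open set. By analyticity $\Delta_*\equiv0$, a contradiction. ∎

**Lemma A.3.** *Under Assumption 3, for all large $n$ and all $c\in[c_0,c_1]$, there is a critical sample $x$ that contains two copies of $y$ and for which $J$ has constant rank near $\hat\theta(x)$.*

*Proof.* No nonzero combination of the scores at $\theta_0$ is constant on the connected set $\mathcal X$. Hence there are smooth compactly supported vector fields $\xi_1,\dots,\xi_d$ on $\mathcal X$ such that the vectors $E_{\theta_0}[\partial_{\xi_j}\nabla\ell(X,\theta_0)]$ form a basis.

Let $\Theta'$ be the union of $\Theta$ and a small closed ball about $\theta_0$. Then $E_{\theta_0}\ell(X,\cdot)$ has a unique, nondegenerate maximum over $\Theta'$ at $\theta_0$. For a sample from $P_{\theta_0}$ and small $a\in\mathbb R^d$, put
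$$M_N(a,\theta)=\frac1N\sum_{i\le N}\ell\Big(X_i+\sum_ja_j\xi_j(X_i),\ \theta\Big).$$
By the uniform law of large numbers, $M_N$ converges almost surely to its expectation, together with its derivatives up to order two. The inverse function theorem gives $a_N\to0$ with $\nabla M_N(a_N,\theta_0)=0$.

Fix one such realization and a large $N$. Near $a_N$, the maximizer of $M_N(a,\cdot)$ over $\Theta'$ is unique, nondegenerate and a local diffeomorphism in $a$. We thus obtain a smooth family of samples $z(\tau)$ of size $N$, for $\tau$ near $\theta_0$, whose maximizer is $\tau$.

Form $x(\tau)$ from $j$ copies of $z(\tau)$, two copies of $y$, and fewer than $N$ copies of a fixed point, so that its size is $n$. Its log likelihood divided by $j$ is that of $z(\tau)$ plus $j^{-1}$ times one of finitely many fixed functions. Its maximizers over $\Theta'$ and $\Theta_0$ are therefore unique, nondegenerate and smooth in $(\tau,1/j)$. The former equals $\tau+O(1/j)$ in $C^1$.

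The LR statistic computed over $\Theta'$ has the form $jG(\tau)+G_1(\tau,1/j)$ with $G,G_1$ smooth. Here $G(\theta_0)=G_1(\theta_0,0)=0$, because the two maximizers coincide at $(\theta_0,0)$. By nondegeneracy, $G(\tau)$ is at least a positive multiple of $\|\psi(\tau)\|^2$.

Let $\mathcal J$ be the sum of squares of the minors of $J$ whose order is the maximal rank of $J$ on $U$. It is a nonzero analytic function. Choose $e\in\mathbb R^d$ whose $\psi$-part is nonzero and lies in $\mathcal K$, and at which the lowest-order Taylor term of $\mathcal J$ at $\theta_0$ does not vanish.

Put $\tau=\theta_0+\sigma e/\sqrt j$. As a function of $\sigma$, the statistic converges in $C^1$ on compact intervals to a positive multiple of $\sigma^2$. So it takes each value $c\in[c_0,c_1]$, with nonzero derivative, at some $\sigma$ in a fixed compact subset of $(0,\infty)$.

The maximizer is then $\theta_0+\sigma e/\sqrt j+O(1/j)$. For large $j$, this point is interior to $\Theta$, so the statistic is LR itself. Also $\mathcal J\ne0$ there, so $J$ has constant rank nearby. ∎

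By the three lemmas, it remains to find a separating $\mathcal E$ of dimension at least $d+2$.

*Theorem 4.2.* Suppose $\dim\mathcal D\le d+1$. Integrating along paths in $\mathcal X$ would give the excluded exponential representation, with the $\eta_j$ spanning $\mathcal D$. So $\dim\mathcal D\ge d+2$.

A common zero $\theta\in\Theta$ of $\mathcal D$ makes $f(\cdot,\theta)/f(\cdot,\theta_0)$ constant, so $\theta=\theta_0$. As in Lemma A.3, some $d$ members of $\mathcal D$ have independent gradients at $\theta_0$. They have no other common zero near $\theta_0$. By compactness, finitely many further members remove all other common zeros. Enlarging their span if necessary gives $\mathcal E$.

*Theorem 4.3.* Cover $\Theta$ by a finite union of closed cubes in $U$. The ring of germs of real-analytic functions along a compact semianalytic set is Noetherian (Frisch, 1967). The ideal generated by $\mathcal D_0$ is therefore generated by finitely many members of $\mathcal D_0$. These have no common zero in $\Theta\setminus\Theta_0$. Enlarging their span gives $\mathcal E$. Neither $\mathcal E$ nor $n_0$ depends on $K$. ∎

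### Proposition 4.4

Let $S=\sum_iX_i$, $P=\|S\|+S_1$ and $Q=\|S\|-S_1$, so that $\mathrm{LR}=2Q$. Put $\gamma=d/2$ and $u=(1-\mu_1)/2\in[0,1]$. Let a bar denote the average over the directions of $(\mu_2,\dots,\mu_{d+1})$, and let $(\gamma)_i$ be the rising factorial. Then
$$\bar L(u)=e^{Q}e^{-uP-(1-u)Q}\sum_i\frac{\{u(1-u)PQ\}^i}{i!\,(\gamma)_i}=e^Q\sum_{j,l}\frac{(\gamma)_{j+l}(-P)^j(-Q)^l}{j!\,l!\,(\gamma)_j(\gamma)_l}\,u^j(1-u)^l.$$
The second equality is the Chu–Vandermonde identity.

For $0<a<1$, define
$$\Lambda g=\int_0^1\{\bar g(u)-\bar g(0)\}u^{-a-1}(1-u)^{\gamma+a-1}du+\frac{\Gamma(-a)\Gamma(\gamma+a)}{\Gamma(\gamma)}\bar g(0).$$
This is continuous in $\bar g\in C^1[0,1]$. Analytic continuation in $a$ of the beta integral gives
$$\Lambda\{u^j(1-u)^l\}=\Gamma(j-a)\Gamma(l+\gamma+a)/\Gamma(j+l+\gamma).$$
The double series therefore factors. Write $M$ for Kummer's function and use $M(b,\gamma,-x)=e^{-x}M(\gamma-b,\gamma,x)$. This gives
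$$\Lambda L=\frac{\Gamma(-a)\Gamma(\gamma+a)}{\Gamma(\gamma)}\;e^{-P}M(\gamma+a,\gamma,P)\;M(-a,\gamma,Q).$$

The constant is negative and the factor in $P$ is positive. The last factor is strictly decreasing in $Q\ge0$, since all its nonconstant Taylor coefficients are negative. At $Q=c/2$ it equals $1$ when $a=0$ and $1-c/d<0$ when $a=1$. Choose $a\in(0,1)$ so that it vanishes there. Then $\Lambda L$ has the same sign as $\mathrm{LR}-c$.

Suppose a test $\varphi'$ is at least as good as the LR test $\varphi$, and let $G=E_\mu(\varphi'-\varphi)$. By continuity $G$ vanishes at the null, and $G\ge0$ elsewhere. Hence $\Lambda G\ge0$. But $\Lambda G=E_0[(\varphi'-\varphi)\Lambda L]$, which is negative unless $\varphi'=\varphi$ almost everywhere. ∎

### Corollary 5.1

Put $\theta=\tan\vartheta$. The function
$$(1+\theta^2)^{n(\nu+1)/2}L(x,\theta)=\prod_i\Big\{\frac{\nu+x_i^2}{\nu\cos^2\vartheta+(x_i\cos\vartheta-\sin\vartheta)^2}\Big\}^{(\nu+1)/2}$$
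is positive and analytic in $\vartheta$, including at $\pm\pi/2$. The weight changes neither the sign of a power difference nor the functions $\Delta$. Hence Lemmas A.1 and A.2 apply on $[-\pi/2,\pi/2]$, with $\Lambda$ acting on this function in place of $L$.

Take $y=(\tau-\eta,\tau,\tau+\eta)$ and $x=(y,y,\tau,\dots,\tau)$. For small $\eta>0$, the likelihood has a unique nondegenerate maximum, at $\tau$. As $\eta\to0$, LR converges locally in $C^1$ to $n(\nu+1)\log(1+\tau^2/\nu)$. So for small $\eta$, some $\tau$ that stays in a compact subset of $(0,\infty)$ makes $x$ critical.

With $g(z)=z/(\nu+z^2)$, the three displacements give multiples of
$$\Delta_j(\theta)=g(y_j)-g(y_j-\theta).$$
They have distinct poles, so they span a space of dimension $3=d+2$. The zeros of $\Delta_j$ are $0$ and $y_j-\nu/y_j$, and the latter values are distinct. Also $\Delta_j(\pm\infty)\neq0$, and $\Delta_j'(0)=g'(y_j)$ vanishes for at most one $j$. The span is therefore separating.

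At $\theta=\tau$, the rows of $J$ for $\tau+\eta$ and $\tau-\eta$ have determinant
$$g'(\eta)\{g(\tau+\eta)-g(\tau-\eta)-2g(\eta)\}=2\eta\,g'(0)\{g'(\tau)-g'(0)\}+o(\eta).$$
This is nonzero for small $\eta$, because $g'(\tau)<g'(0)$. So $J$ has rank two near $\tau$, and Lemmas A.1 and A.2 give the result. ∎
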